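# Measuring Independence in a Stream with Space Polynomial in the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stream of $k$-tuples over $[n]$ defines a joint distribution and the product of its marginals. We give a one-pass algorithm that approximates their statistical distance within a factor $1\pm\epsilon$, using space and update time polynomial in $k$, $1/\epsilon$ and $\log(nm)$, where $m$ is the stream length. The bound of Braverman and Ostrovsky is doubly exponential in $k$. The best previous bound, due to Li, Woodruff and Yasuda, is $2^{O(k^2)}(k\epsilon^{-1}\log n)^{O(k)}$. Our algorithm also allows deletions.

## 1. Introduction

Let $n,k,m\ge2$ and $0<\epsilon,\delta\le 1/2$. A stream has at most $m$ updates, each inserting or deleting a tuple in $[n]^k$. The final frequency tensor $f$ is nonnegative and nonzero. Let $P=f/\|f\|_1$, and let $p_1,\dots,p_k$ be its marginals. The *independence problem* is to approximate
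$$\Delta=\|P-p_1\otimes\cdots\otimes p_k\|_1,$$
which is twice the statistical distance, within a factor $1\pm\epsilon$ with probability at least $1-\delta$.

### Previous results

- Indyk and McGregor [IM] introduced the problem and gave an $O(\log n)$-approximation for $k=2$.
- Braverman and Ostrovsky [BO] gave a $(1\pm\epsilon)$-approximation in space $O\big((\epsilon^{-1}\log(nm/\delta))^{(30+k)^k}\big)$.
- Li, Woodruff and Yasuda [LWY] reduced the space and update time to $2^{O(k^2)}(k\epsilon^{-1}\log n)^{O(k)}$, for $m=\mathrm{poly}(n^k)$ and constant $\delta$. To our knowledge, this is the best previous bound.

Two later works treat related problems. Swartworth and Woodruff [SW] give constant-distortion $\ell_1$ embeddings for tensors with two or three modes. Bhattacharyya, Cormode, Fu and Meel [BCFM] approximate statistical distance by compressing one coordinate at a time, given succinct descriptions of both distributions.

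### New results

**Theorem 1.** The independence problem has a one-pass algorithm that stores
$$(k/\epsilon)^{O(1)}\cdot\log^{12}n\cdot\log(nm)\cdot\log(1/\delta)$$
bits, including its randomness. All implied constants are absolute. The time and workspace for an update, and for computing the answer, are polynomial in $k$, $1/\epsilon$, $\log(nm)$ and $\log(1/\delta)$.

The same holds if $p_1,\dots,p_k$ are arbitrary distributions on $[n]$, each defined by its own stream of at most $m$ updates.

The proof gives exponent 147 for $k/\epsilon$, which we have not optimized. It uses the case $s=2$ of the next theorem.

**Theorem 2.** Let $s\ge1$, $N\ge2$ and $0<\gamma,\delta\le1/2$. There is a random linear map $\mathcal L:\mathbb R^{[N]^s}\to\mathbb R^t$ with
$$t\le\gamma^{-3}\big(C\log(Ns/\gamma)\big)^{s+2}\log(1/\delta),$$
where $C$ is an absolute constant, such that:

1. For each fixed $V$, a decoder computes from $\mathcal LV$ a $(1\pm\gamma)$-approximation of $\|V\|_1$ with probability at least $1-\delta$.
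2. There are linear maps $\mathcal L^1,\dots,\mathcal L^s:\mathbb R^N\to\mathbb R^t$ such that $\mathcal L(v_1\otimes\cdots\otimes v_s)$ can be computed from $\mathcal L^1v_1,\dots,\mathcal L^sv_s$.
3. The maps are specified by $O(t)$ random bits and have integer entries of $O(s\log(Ns/\gamma))$ bits. Generating a column, and the computations in 1 and 2, take time polynomial in $t$ and the bit length of the numbers involved.

Taking $s=k$ already solves the independence problem with
$$\epsilon^{-3}\big(O(\log(nk/\epsilon))\big)^{k+2}\log(nmk/\epsilon)\log(1/\delta)$$
bits. This removes the factor $2^{O(k^2)}$ from [LWY] and replaces $\epsilon^{-O(k)}$ by $\epsilon^{-3}$. It is the better of our two bounds for small $k$.

A standard reduction shows that Theorem 1 has the right form.

**Proposition 3.** Let $k\ge3$, $\epsilon\le1/8$, $\delta=1/10$ and $\epsilon^{-1}k\log_2 n\le n^{k-2}$. Every one-pass algorithm for insertion-only streams with $m=4n^{2k}$ needs $\Omega(\epsilon^{-1}k\log n)$ bits.

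In this range, the space complexity is therefore $(k\epsilon^{-1}\log n)^{\Theta(1)}$.

### Idea of the proof

Earlier algorithms nest one sketch per coordinate, so the costs multiply. We use only two-mode sketches and never form a sketch of the full product distribution.

We embed $\ell_1$ into Hilbert space so that distances become squared distances. Tensoring with a probability vector then becomes a linear isometry. After the stream ends, we build the embedded difference one coordinate at a time. At each step we project onto the span of a few *landmarks*, which come from random substreams.

The projection may change the vector substantially. However, an exact identity shows that the resulting error is an inner product with a single vector $g_l$. This vector is an average, so random landmarks nearly span it. The projections are contractions, so errors add over the $k$ steps.

The proof uses several known tools: the negative-type embedding of $\ell_1$ [DL], Maurey's empirical method [Pi], Nyström approximation [WS], and subsampling at geometric rates [IW]. Sections 2–5 prove Theorem 1, Section 6 proves Theorem 2, and Section 7 proves Proposition 3.

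## 2. A recursion in Hilbert space

From now on $p_1,\dots,p_k$ are arbitrary distributions on $[n]$. Let $P_l$ be the marginal of $P$ on its first $l$ coordinates, and let $Q_l=p_1\otimes\cdots\otimes p_l$, with $P_0=Q_0=1$. Put
$$\sigma_l=\|P_l-P_{l-1}\otimes p_l\|_1,\qquad \Sigma=\sum_{l=1}^k\sigma_l .$$

Marginalization contracts $\ell_1$ distance, so $\|P_l-Q_l\|_1\le\Delta$ and hence $\sigma_l\le2\Delta$. Also $\|P_l-Q_l\|_1\le\sigma_l+\|P_{l-1}-Q_{l-1}\|_1$. Thus $\Delta\le\Sigma\le2k\Delta$.

In Sections 2–4, assume $\Delta>0$ and fix a number $\Lambda\in[\Sigma,2\Sigma]$. Then
$$\Delta\le\Lambda\le4k\Delta. \tag{1}$$
Set
$$K=\lceil10^7k^5/\epsilon^2\rceil,\qquad \lambda=\Lambda/K,\qquad W=\sqrt{k\Lambda}.$$

Let $H_l=L_2([n]^l\times\mathbb R)$, with counting measure times Lebesgue measure. Norms without subscripts are Hilbert norms or operator norms. For $v\in\mathbb R^{[n]^l}$, define $\Psi(v)\in H_l$ by
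$$\Psi(v)(x,\xi)=\mathbf 1[\xi<v(x)]-\mathbf 1[\xi<0].$$
Then
$$\|\Psi(v)-\Psi(v')\|^2=\|v-v'\|_1. \tag{2}$$

Define $J_l:H_{l-1}\to H_l$ by
$$(J_l\phi)((x,a),\xi)=\phi(x,\xi/p_l(a))$$
when $p_l(a)>0$, and by $0$ otherwise. A change of variables gives $\|J_l\phi\|^2=\sum_ap_l(a)\|\phi\|^2=\|\phi\|^2$. So $J_l$ is a linear isometry. It satisfies
$$J_l\Psi(v)=\Psi(v\otimes p_l). \tag{3}$$

Write $J_{l\to j}=J_j\cdots J_{l+1}$, with $J_{l\to l}=I$. Define
$$e_l=\Psi(P_l)-J_l\Psi(P_{l-1}),\qquad g_l=J_{l\to k}^*\Psi(P)-\Psi(P_l).$$
We have $\|e_l\|^2=\sigma_l$, so $\sum_l\|e_l\|\le W$ by Cauchy–Schwarz.

Let $\Pi_l$ be a self-adjoint operator on $H_l$ of norm at most 1, for $1\le l<k$. Consider the recursion
$$z_0=0,\qquad w_l=J_lz_{l-1}+e_l,\qquad z_l=\Pi_lw_l, \tag{4}$$
and the estimate
$$\widehat\Delta=\sum_{l=1}^k\big(\sigma_l+2\langle J_lz_{l-1},e_l\rangle\big). \tag{5}$$

**Lemma 4.** We have $\|w_l\|\le W$ and
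$$\Delta-\widehat\Delta=2\sum_{l=1}^{k-1}\langle w_l,(I-\Pi_l)g_l\rangle .$$

*Proof.* Induction gives $\|w_l\|\le\sum_{j\le l}\|e_j\|\le W$.

Let $d_l=\Psi(P_l)-\Psi(Q_l)$. Then $d_0=0$, and $d_l=J_ld_{l-1}+e_l$ by (3). Expanding the squared norms gives
$$\Delta=\|d_k\|^2=\sum_{j=1}^k\big(\sigma_j+2\langle J_jd_{j-1},e_j\rangle\big).$$
Also $d_l-z_l=J_l(d_{l-1}-z_{l-1})+(I-\Pi_l)w_l$, so
$$J_j(d_{j-1}-z_{j-1})=\sum_{l=1}^{j-1}J_{l\to j}(I-\Pi_l)w_l .$$
Therefore
$$\Delta-\widehat\Delta=2\sum_{l=1}^{k-1}\Big\langle(I-\Pi_l)w_l,\ \sum_{j=l+1}^kJ_{l\to j}^*e_j\Big\rangle .$$
Since $J_j^*J_j=I$,
$$J_{l\to j}^*e_j=J_{l\to j}^*\Psi(P_j)-J_{l\to j-1}^*\Psi(P_{j-1}).$$
The inner sum telescopes to $g_l$. Self-adjointness of $I-\Pi_l$ finishes the proof. ∎

## 3. Landmarks

Fix $1\le l<k$. For a suffix $y\in[n]^{k-l}$, let $P^y=P(\cdot,y)\in\mathbb R^{[n]^l}$, and define
$$\pi(y)=\|P^y\|_1,\qquad q(y)=(p_{l+1}\otimes\cdots\otimes p_k)(y),\qquad F^y=P^y-\pi(y)P_l .$$
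For a set $S$ of suffixes, $P^S$, $\pi(S)$ and $F^S$ denote the corresponding sums over $y\in S$.

When $q(y)>0$, put
$$\beta_y=\frac{\pi(y)}{q(y)}-1,\qquad u_y=\frac{P^y}{q(y)}-P_l=\frac{F^y}{q(y)}+\beta_yP_l .$$
Sums involving $u_y$ or $\beta_y$ range over these $y$ only. Marginalization and the triangle inequality give
$$\begin{aligned}
\sum_yq(y)|\beta_y|&\le\|\pi-q\|_1\le\Delta,\\
\sum_yq(y)\|u_y\|_1&\le\|P-P_l\otimes q\|_1\le2\Delta,\\
\sum_y\|F^y\|_1&=\|P-P_l\otimes\pi\|_1\le3\Delta .
\end{aligned}\tag{6}$$

Define $\psi_l(u)=\Psi(P_l+u)-\Psi(P_l)$. Then $\psi_l(0)=0$ and $\|\psi_l(u)-\psi_l(u')\|^2=\|u-u'\|_1$. A change of variables shows that
$$(J_{l\to k}^*\phi)(x,\xi)=\sum_{y:\,q(y)>0}q(y)\,\phi((x,y),q(y)\xi).$$
Taking $\phi=\Psi(P)$ and using $\sum_yq(y)=1$, we get
$$g_l=\sum_yq(y)\,\psi_l(u_y). \tag{7}$$

We now define a short list of vectors whose images under $\psi_l$ nearly span this average. The definition does not require knowing $q$.

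Let $L=\lceil\log_2(K^2n^k)\rceil$. For each $r\in[K^2]$, independently draw a hash function $[n]^{k-l}\to\{0,1\}^L$ with uniform, pairwise independent values. For $i\in[L]$, let $S_{r,i}$ be the set of suffixes whose $r$th hash value starts with $i$ zeros. The **landmarks** at level $l$ are
$$u_{r,i,a,b}=\frac{a2^i}{K^2}F^{S_{r,i}}+b\lambda P_l, \tag{8}$$
where $r\in[K^2]$, $i\in[L]$, $a\in[K]$, and $b$ is an integer with $|b|\le K^2$. Counting repetitions, their number is
$$T=K^3L(2K^2+1).$$

Let $A_l:\mathbb R^T\to H_l$ be the linear map with columns $\psi_l(u_{r,i,a,b})$. In (4) we use the regularized projection
$$\Pi_l=A_l(A_l^*A_l+\lambda I)^{-1}A_l^* .$$
It is self-adjoint and satisfies $0\preceq\Pi_l\preceq I$. Hence, for every $g\in H_l$,
$$\|(I-\Pi_l)g\|^2\le\langle g,(I-\Pi_l)g\rangle=\min_{c\in\mathbb R^T}\big(\|g-A_lc\|^2+\lambda\|c\|^2\big). \tag{9}$$
The equality follows by substituting the minimizer $c=(A_l^*A_l+\lambda I)^{-1}A_l^*g$.

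**Lemma 5.** $\mathbb E\|(I-\Pi_l)g_l\|\le9\sqrt\lambda$.

*Proof.* We construct a vector $c$ to use in (9). This vector is needed only for the analysis.

*Step 1: discard exceptional suffixes.* Call $y$ *good* if $q(y)\ge1/(Kn^k)$ and $|\beta_y|\le K\Lambda$. By (1), (6) and Markov's inequality, the other suffixes have total $q$-mass at most $2/K$. Let $g^\circ$ be the sum (7) restricted to good $y$. Cauchy–Schwarz and (6) give
$$\|g_l-g^\circ\|\le\sum_{y\text{ not good}}q(y)\|u_y\|_1^{1/2}\le\sqrt{(2/K)\cdot2\Delta}\le2\sqrt\lambda. \tag{10}$$

*Step 2: sample.* For good $y$, let $i(y)=\lceil\log_2(K/q(y))\rceil$. Then $i(y)\in[L]$ and $K\le q(y)2^{i(y)}<2K$. Define
$$\omega_{r,y}=\frac{q(y)2^{i(y)}}{K^2}\,\mathbf 1[y\in S_{r,i(y)}],\qquad g'=\sum_{r}\sum_{y\text{ good}}\omega_{r,y}\psi_l(u_y).$$
The variables $\omega_{r,y}$ are pairwise independent. Each has mean $q(y)/K^2$ and variance at most $2q(y)/K^3$. Consequently $\mathbb E\sum_{r,y}\omega_{r,y}\le1$ and $\mathbb Eg'=g^\circ$. Moreover,
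$$\mathbb E\|g'-g^\circ\|^2=\sum_{r,y}\operatorname{Var}(\omega_{r,y})\|u_y\|_1\le\frac{4\Delta}K\le4\lambda. \tag{11}$$

*Step 3: replace samples by landmarks.* Fix a good $y$ and write $i=i(y)$. Let
$$a=\Big\lfloor\frac{K^2}{q(y)2^i}\Big\rfloor\in[K],\qquad \alpha=\frac{a2^i}{K^2}.$$
Then
$$0\le\frac1{q(y)}-\alpha\le\frac2{Kq(y)},\qquad \alpha2^{-i}\le\frac1K .$$
Since $|\beta_y|\le K^2\lambda$, there is an integer $b$ with $|b|\le K^2$ and $|\beta_y-b\lambda|\le\lambda$. Put $\tilde u_{r,y}=u_{r,i,a,b}$. If $y\in S_{r,i}$, then
$$\|u_y-\tilde u_{r,y}\|_1\le\frac{2\|F^y\|_1}{Kq(y)}+\alpha\sum_{y'\in S_{r,i}\setminus\{y\}}\|F^{y'}\|_1+\lambda .$$

Conditional on $y\in S_{r,i}$, every other suffix lies in $S_{r,i}$ with probability $2^{-i}$. By (6), the middle term has conditional expectation at most $3\Delta/K$. Thus
$$\mathbb E\sum_{r,y}\omega_{r,y}\|u_y-\tilde u_{r,y}\|_1\le\frac{6\Delta}K+\frac{3\Delta}K+\lambda\le10\lambda .$$

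Form $c\in\mathbb R^T$ by adding each $\omega_{r,y}$ to the coordinate of the landmark $\tilde u_{r,y}$. Then $\mathbb E\|c\|\le\mathbb E\|c\|_1\le1$. By Cauchy–Schwarz,
$$\mathbb E\|g'-A_lc\|\le\mathbb E\sum_{r,y}\omega_{r,y}\|u_y-\tilde u_{r,y}\|_1^{1/2}\le\sqrt{10\lambda}. \tag{12}$$

Finally, (9) gives $\|(I-\Pi_l)g_l\|\le\|g_l-A_lc\|+\sqrt\lambda\|c\|$. By (10)–(12), the expectation of the right side is at most $(2+2+\sqrt{10}+1)\sqrt\lambda\le9\sqrt\lambda$. ∎

The bound $\|w_l\|\le W$ holds for every choice of hash functions. Lemmas 4 and 5 and inequality (1) therefore give
$$\mathbb E|\Delta-\widehat\Delta|\le18kW\sqrt\lambda\le\frac{72k^{5/2}\Delta}{\sqrt K}\le\frac{\epsilon\Delta}{40}.$$
By Markov's inequality,
$$\Pr\big[\,|\Delta-\widehat\Delta|>\epsilon\Delta/2\,\big]\le1/20. \tag{13}$$

## 4. Running the recursion with approximate data

Set $A_0=0$ and $c_0=0$. Define $T\times T$ matrices and $T$-dimensional vectors by
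$$G_l=A_l^*A_l,\qquad C_l=A_l^*J_lA_{l-1},\qquad \eta_l=A_l^*e_l,\qquad \zeta_l=A_{l-1}^*J_l^*e_l .$$
In terms of these, (4) and (5) say that $z_l=A_lc_l$, where
$$\begin{aligned}
(G_l+\lambda I)c_l&=C_lc_{l-1}+\eta_l\qquad(1\le l<k),\\
\widehat\Delta&=\sum_{l=1}^k\big(\sigma_l+2\zeta_l^{\mathsf T}c_{l-1}\big).
\end{aligned}\tag{14}$$

**Lemma 6.** Suppose each $\sigma_l$, and each entry of $G_l,C_l,\eta_l,\zeta_l$ in (14), is perturbed by at most $\lambda/(KT)$. Then the perturbed systems are nonsingular, and their output $\widetilde\Delta$ satisfies $|\widetilde\Delta-\widehat\Delta|\le\epsilon\Delta/2$.

*Proof.* Put $\tau=1/K$, and mark perturbed quantities with tildes. Each matrix or vector changes by at most $\tau\lambda$ in norm.

Let $B_l=(G_l+\lambda I)^{1/2}$. Then $\|B_l^{-1}\|\le\lambda^{-1/2}$ and $\|A_lB_l^{-1}\|\le1$. It follows that:

- $M_l=B_l^{-1}C_lB_{l-1}^{-1}$ has norm at most 1;
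- $x_l=B_lc_l=B_l^{-1}A_l^*w_l$ has norm at most $W$;
- $\|B_{l-1}^{-1}\zeta_l\|\le\|e_l\|$.

Let $\tilde x_l=B_l\tilde c_l$, with $x_0=\tilde x_0=0$. Multiplying the exact and perturbed systems by $B_l^{-1}$ gives
$$x_l=M_lx_{l-1}+B_l^{-1}\eta_l,$$
$$(I+E_l)\tilde x_l=(M_l+E_l')\tilde x_{l-1}+B_l^{-1}\eta_l+\nu_l,$$
where $\|E_l\|,\|E_l'\|\le\tau$ and $\|\nu_l\|\le\tau\sqrt\lambda\le\tau W$. In particular, $I+E_l$ is invertible. Subtracting,
$$(I+E_l)(\tilde x_l-x_l)=(M_l+E_l')(\tilde x_{l-1}-x_{l-1})+E_l'x_{l-1}-E_lx_l+\nu_l .$$
So $\rho_l=\|\tilde x_l-x_l\|$ satisfies
$$(1-\tau)\rho_l\le(1+\tau)\rho_{l-1}+3\tau W .$$
Since $8k\tau\le1$, induction gives $\rho_l\le4l\tau W\le W$. Therefore
$$|\tilde\zeta_l^{\mathsf T}\tilde c_{l-1}-\zeta_l^{\mathsf T}c_{l-1}|\le\|e_l\|\rho_{l-1}+\tau\sqrt\lambda\,\|\tilde x_{l-1}\|\le4k\tau W\|e_l\|+2\tau W^2 .$$
Summing over $l$ and using (1),
$$|\widetilde\Delta-\widehat\Delta|\le k\tau\lambda+12k\tau W^2\le\frac{13k^2\Lambda}K\le\frac{52k^3\Delta}K\le\frac{\epsilon\Delta}2.\qquad∎$$

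We next express the data in (14) through $\ell_1$ distances. For $1\le l<k$, let $X_l$ consist of $P_l$ and all $P_l+u$, where $u$ is a landmark at level $l$. Let $X_0=\{P_0\}$ and $X_k=\{P\}$. For $1\le l\le k$, put
$$\mathcal V_l=X_l\cup\{v\otimes p_l:v\in X_{l-1}\}.$$
Each $\mathcal V_l$ has at most $2T+2$ members. Set
$$\gamma=\frac1{250kK^3LT}.$$

**Lemma 7.** With probability at least $19/20$ over the hash functions, any $(1\pm\gamma)$-approximations of the pairwise $\ell_1$ distances within each $\mathcal V_l$ give the data in (14) to the accuracy required by Lemma 6.

*Proof.* By (3), each $\sigma_l$ and each entry of $G_l,C_l,\eta_l,\zeta_l$ has the form
$$\langle\Psi(v_1)-\Psi(v_2),\Psi(v_3)-\Psi(v_4)\rangle,\qquad v_1,\dots,v_4\in\mathcal V_l .$$
By (2), this equals
$$\tfrac12\big(\|v_1-v_4\|_1+\|v_2-v_3\|_1-\|v_1-v_3\|_1-\|v_2-v_4\|_1\big). \tag{15}$$
Using the approximate distances changes (15) by at most $2\gamma\operatorname{diam}(\mathcal V_l)$.

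By (6), $\mathbb E[2^i\|F^{S_{r,i}}\|_1]\le3\Lambda$. There are at most $kK^2L$ triples $(l,r,i)$. So, with probability at least $19/20$, the sum of all these variables is at most $60kK^2L\Lambda$. On this event, (8) shows that every landmark has $\ell_1$ norm at most $60kKL\Lambda+K\Lambda\le61kKL\Lambda$. Hence
$$\operatorname{diam}(\mathcal V_l)\le122kKL\Lambda+\sigma_l\le123kK^2L\lambda .$$
The error in (15) is then at most $246\gamma kK^2L\lambda\le\lambda/(KT)$. ∎

## 5. Proof of Theorem 1

The parameters $K,L,T,\gamma$ and the sets $S_{r,i}$ do not depend on the data or on $\Lambda$.

**Initialization.** Draw the hash functions of Section 3 for all levels. View $\mathbb R^{[n]^l}$ as the space of two-mode tensors on $[n]^{l-1}\times[n]$, padding both modes to size $N=n^k$. For each $l\in[k]$, draw two independent maps from Theorem 2 with $s=2$:

- a *coarse* map, with accuracy $1/3$ and failure probability $1/(20k)$;
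- a *fine* map, with accuracy $\gamma$ and failure probability $1/(20k(2T+2)^2)$.

Below, $\mathcal L_l$ stands for each of these two maps, and $\mathcal L_l^1,\mathcal L_l^2$ for its one-mode maps.

**During the stream.** Let $m_0=\sum_x f(x)$. The *base vectors* at level $l$ are $m_0P_l$ and, when $1\le l<k$, the vectors $m_0P^{S_{r,i}}$. These are integer count vectors. An update to the tuple $(x,y)$ changes coordinate $x$ of $m_0P^S$ by $\pm1$ if $y\in S$, and otherwise leaves that vector unchanged. We maintain:

- $m_0$ and all the counts $m_0\pi(S_{r,i})$;
- $\mathcal L_lv$ for each base vector $v$ at level $l\ge1$;
- $\mathcal L_{l+1}^1v$ for each base vector $v$ at level $l<k$;
- the image under $\mathcal L_l^2$ of the count vector defining $p_l$, and the total of that count vector.

All of these are linear in the counts, so deletions are allowed.

**After the stream.**

1. Use the coarse sketches and part 2 of Theorem 2 to estimate each $\sigma_l$. Let $\Lambda$ be $3/2$ times the sum of the estimates. If $\Lambda=0$, output 0.
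2. By (8), each member of $X_l$ is a linear combination of at most two base vectors, with coefficients that are now known. Use linearity and part 2 of Theorem 2 to form the fine sketch of every member of $\mathcal V_l$. Subtract and decode to estimate all pairwise distances within each $\mathcal V_l$.
3. Compute the inner products by (15), solve (14), and output $\widetilde\Delta$. If a system is singular, output 0.

**Correctness.** With probability at least $19/20$, step 1 gives $\Sigma\le\Lambda\le2\Sigma$. Fix such an outcome of the coarse maps. If $\Delta=0$, the output is 0. Otherwise, three further events can fail, each with probability at most $1/20$:

- the bound $|\Delta-\widehat\Delta|\le\epsilon\Delta/2$ from (13);
- the event in Lemma 7;
- the event that all distances in step 2 are estimated within a factor $1\pm\gamma$.

For the last event, the sets $\mathcal V_l$ are independent of the fine maps, so a union bound applies.

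By Lemma 6, $|\widetilde\Delta-\Delta|\le\epsilon\Delta$ with probability at least $4/5$. The median of $O(\log(1/\delta))$ independent runs fails with probability at most $\delta$.

**Resources.** Put $\kappa=k/\epsilon$. Then
$$K=O(\kappa^5),\quad L=O(\kappa\log n),\quad T=O(\kappa^{26}\log n),\quad 1/\gamma=O(\kappa^{43}\log^2n).$$
Each fine sketch has
$$O\big(\gamma^{-3}\log^4(n^k/\gamma)\log(kT)\big)=O(\kappa^{134}\log^{11}n)$$
counters, each of $O(\kappa\log(nm))$ bits. One run stores $O(kK^2L)=O(\kappa^{12}\log n)$ sketches. It therefore stores $O(\kappa^{147}\log^{12}n\log(nm))$ bits. This also covers the coarse sketches and all random seeds.

Updates and decoding take polynomial time by Theorem 2. The perturbed equations (14) form one rational linear system with fewer than $kT$ unknowns and coefficients of polynomial bit length. It can be solved exactly in polynomial time and space. ∎

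## 6. Proof of Theorem 2

Notation in this section is local. We rescale entries by random weights, in the spirit of priority sampling [DLT] and precision sampling [AKO]. We then take the third-largest entry along each mode in turn. The third-largest entry has a bounded second moment, so we can average once at the end instead of once per mode.

Let $r=\lceil100s/\gamma\rceil$, $D=r^4$ and $\mathcal I=[N]\times[D]$. Let $M$ be the least power of two with $M\ge NDr^2$. Draw $10r$-wise independent variables $U_{a,j}$, uniform on $[M]$, for $(a,j)\in\mathcal I$. A random polynomial over $\mathbb F_M$ generates them from $O(r\log M)$ bits. Define
$$w_{a,j}=\frac{\lfloor M^2/U_{a,j}\rfloor}{MD}.$$
For every $a$,
$$\mathbb E\sum_jw_{a,j}\le\sum_{u=1}^M\frac1u\le1+\ln M. \tag{16}$$
Write $\max_3$ for the third-largest member of a list, counting multiplicity.

**Lemma 8.** For $v\in\mathbb R_{\ge0}^N$, let $Y(v)=2\max_3\{v_aw_{a,j}:(a,j)\in\mathcal I\}$. Then
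$$\big|\mathbb EY(v)-\|v\|_1\big|\le\frac{10}r\|v\|_1,\qquad \mathbb EY(v)^2\le6\|v\|_1^2 .$$

*Proof.* By homogeneity, assume $\|v\|_1=1$. Let $Z$ be the third-largest of the numbers $v_aM/(DU_{a,j})$. Then $(1-1/M)\,2Z\le Y(v)\le2Z$.

For $\theta>0$, let $X$ count how many of these numbers are at least $\theta$. It is a sum of $10r$-wise independent indicators with means
$$\rho_{a,j}=\min\Big\{1,\ \frac1M\Big\lfloor\frac{Mv_a}{D\theta}\Big\rfloor\Big\}.$$
Their sum $\mu$ is at most $1/\theta$. Thus
$$\Pr[Z\ge\theta]=\Pr[X\ge3]\le\theta^{-3}/6. \tag{17}$$
This gives $\mathbb EZ^2\le1+\frac13\int_1^\infty\theta^{-2}\,d\theta=4/3$, which proves the second claim.

Now let $1/r\le\theta\le r$. Then $\rho_{a,j}\le r^{-3}$ and $1/\theta-r^{-2}\le\mu\le1/\theta\le r$. We make three replacements, each changing $\Pr[X\ge3]$ by at most $r^{-2}$.

First, make the indicators fully independent. By the Bonferroni inequalities, consecutive partial sums of
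$$\sum_{j\ge3}(-1)^{j-3}\binom{j-1}2\,\mathbb E\binom Xj$$
lie on opposite sides of $\Pr[X\ge3]$. The partial sums ending at $d-1$ and at $d=10r$ are the same under both distributions. They differ from each other by at most $d^2\mu^d/d!\le d^2(e/10)^d\le r^{-2}$.

Second, replace the independent sum by $\mathrm{Poisson}(\mu)$. Le Cam's inequality [LC] bounds the total variation distance by $\sum\rho_{a,j}^2\le r^{-2}$.

Third, replace $\mathrm{Poisson}(\mu)$ by $\mathrm{Poisson}(1/\theta)$. This costs at most $1/\theta-\mu\le r^{-2}$.

Let $\Gamma$ be a sum of three independent standard exponentials. Then $\Pr[\mathrm{Poisson}(1/\theta)\ge3]=\Pr[1/\Gamma\ge\theta]$, and this probability also obeys the bound in (17). Moreover $\mathbb E[1/\Gamma]=1/2$. Integrating the difference of the tails over $(0,1/r)$, $[1/r,r]$ and $(r,\infty)$ gives
$$\Big|\mathbb EZ-\frac12\Big|\le\frac1r+\frac3r+\frac1{12r^2}.$$
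Since $M\ge r^2$, the first claim follows. ∎

**The nested estimator.** Take independent copies $w^1,\dots,w^s$ of the weights. For $V\in\mathbb R^{[N]^s}$, define $\widehat V\in\mathbb R^{\mathcal I^s}$ by
$$\widehat V((a_1,j_1),\dots,(a_s,j_s))=V(a_1,\dots,a_s)\prod_{l=1}^sw^l_{a_l,j_l}.$$
Let $\Phi(X)=|X|$ for a scalar $X$. For a tensor $X$, define recursively
$$\Phi(X)=2\max\nolimits_3\{\Phi(X(\iota,\cdot)):\iota\in\mathcal I\}.$$
The function $\Phi$ is positively homogeneous. On tensors with $s$ modes it satisfies
$$|\Phi(X)-\Phi(X')|\le2^s\|X-X'\|_\infty. \tag{18}$$

We have $\Phi(\widehat V)=Y(v)$, where $Y$ uses the weights $w^1$ and $v_a=\Phi(\widehat{V(a,\cdot)})$ depends only on $w^2,\dots,w^s$. Condition on the latter weights, apply Lemma 8, and induct on the number of modes. Linearity of expectation puts $\mathbb E\Phi(\widehat V)$ between $(1-10/r)^s\|V\|_1$ and $(1+10/r)^s\|V\|_1$. Minkowski's inequality, which needs no independence among the $v_a$, gives
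$$(\mathbb E\Phi(\widehat V)^2)^{1/2}\le\sqrt6\sum_a(\mathbb Ev_a^2)^{1/2}.$$
Together with (16), this yields
$$\begin{aligned}
\big|\mathbb E\Phi(\widehat V)-\|V\|_1\big|&\le(\gamma/5)\|V\|_1,\\
\mathbb E\Phi(\widehat V)^2&\le6^s\|V\|_1^2,\\
\mathbb E\|\widehat V\|_1&\le(1+\ln M)^s\|V\|_1 .
\end{aligned}\tag{19}$$

**Sketching $\widehat V$.** We combine additive hashing [Pa] with the bit tests of [CM]. Let $R=\lceil160\cdot6^s/\gamma^2\rceil$. Let $B$ be the least power of two with $B\ge160(2+2\ln M)^s/\gamma$.

Independently draw hash functions $h_1,\dots,h_s:\mathcal I\to\mathbb Z_B$, each with uniform, pairwise independent values. Put the index $(\iota_1,\dots,\iota_s)$ in bucket $\sum_lh_l(\iota_l)\bmod B$. Two distinct indices collide with probability $1/B$.

Encode an index by concatenating the binary encodings of its $s$ components. For each bucket, store the sum of its entries of $\widehat V$. For each bit position, also store the sum over the bucket's indices having a 1 in that position. The sum over those having a 0 is obtained by subtraction. Build $O(\log(R|\mathcal I|^s))=O(s\log M)$ independent tables of this kind.

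Condition on the weights, and put $\nu=4\|\widehat V\|_1/B$. For a given index and table, the other entries in its bucket have total absolute value at most $\nu$ with probability at least $3/4$. By Chernoff and union bounds, with probability at least $1-1/(10R)$ this holds for every index in a strict majority of the tables.

Read one candidate index from each bucket by choosing, in each bit position, the bit whose sum has the larger absolute value. Discard invalid encodings. On the event above, every index whose entry exceeds $\nu$ in absolute value is a candidate. Let $\widetilde V$ assign to each candidate the median of its bucket sums over the tables, and 0 to all other indices. Then $\|\widetilde V-\widehat V\|_\infty\le\nu$, so (18) gives
$$|\Phi(\widetilde V)-\Phi(\widehat V)|\le2^s\nu .$$
Since $\widetilde V$ is given by a short list of nonzero entries, $\Phi(\widetilde V)$ can be computed in polynomial time.

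**Averaging.** Run $R$ independent copies of the whole construction and average the values $\Phi(\widetilde V)$. Each of the following events has probability at least $9/10$.

- All $R$ reconstructions succeed.
- The average of $\Phi(\widehat V)$ is within $\gamma\|V\|_1/4$ of its mean. This follows from (19) and Chebyshev's inequality.
- The average of $2^s\nu$ is at most $\gamma\|V\|_1/4$. This follows from Markov's inequality, since its expectation is at most $\gamma\|V\|_1/40$.

With probability at least $7/10$, the total error is therefore at most $\gamma\|V\|_1$. Taking the median of $O(\log(1/\delta))$ such averages proves part 1.

If $V=v_1\otimes\cdots\otimes v_s$, then $\widehat V$ is also a tensor product. Its vector of bucket sums is the cyclic convolution of the $s$ one-mode vectors of bucket sums. Restricting a bit changes only the factor containing that bit. Letting $\mathcal L^l$ store the one-mode bucket sums and bit sums proves part 2.

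The number of counters is $t=O(RB(s\log M)^2\log(1/\delta))$. This is the stated bound, because $\log M=O(\log(Ns/\gamma))$. Each copy uses $O(sr\log M+s^3\log^2M)=O(B(s\log M)^2)$ random bits. Scaling each mode by $MD$ makes all matrix entries integers of size at most $(DM^2)^s$. This proves part 3. ∎

## 7. Proof of Proposition 3

We use the standard reduction with geometric weights, as in [KNW]. In *augmented indexing*, Alice has $z\in\{0,1\}^N$. Bob has $i$ and $z_{i+1},\dots,z_N$, and must output $z_i$. Any one-way protocol with success probability $2/3$ uses $\Omega(N)$ bits [MNSW].

Let $d=\lceil k\log_2n\rceil$, $t=\lfloor1/(8\epsilon)\rfloor$ and $N=dt\le n^{k-2}$. Identify $[N]$ with a subset of $[n]^{k-2}$, and put $\omega_a=2^{\lceil a/t\rceil}$ for $a\in[N]$. Alice forms the vector $x$ with $x_a=\omega_az_a$ on $[N]$ and zeros elsewhere. Bob forms $y$, equal to $x$ at positions $a>i$ and zero elsewhere. He also forms $y'$ by adding $\omega_i$ to coordinate $i$ of $y$. Then
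$$\|x-y\|_1-\|x-y'\|_1=(2z_i-1)\,\omega_i .$$
Both norms are at most $2t\omega_i$. So $(1\pm\epsilon)$-approximations of them have additive error at most $\omega_i/4$ each, and determine $z_i$.

For each $a\in[n]^{k-2}$ and $b,c\in\{1,2\}$, Alice inserts $2^d+(-1)^{b+c}x_a$ copies of $(a,b,c)$. She sends the algorithm's state to Bob, who inserts $2^d-(-1)^{b+c}y_a$ copies. The stream has length $m'=2^{d+3}n^{k-2}\le4n^{2k}$. The product of its marginals is uniform on $[n]^{k-2}\times\{1,2\}^2$, so $\Delta=4\|x-y\|_1/m'$.

Bob repeats this with $y'$, starting from the same message. Both estimates are accurate with probability at least $4/5$. The state therefore has $\Omega(N)=\Omega(\epsilon^{-1}k\log n)$ bits. ∎
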